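\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}

\newtheorem*{problem}{Generation Problem}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
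\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Hecke fields and central $L$-values in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L(s,\Pi)$ be the standard $L$-function of a unitary cohomological cuspidal representation of $\GL_{2m}$ of symplectic type over a totally real field, or a Rankin--Selberg $L$-function for $\GL_{m+1}\times\GL_m$ of balanced cohomological weight over any number field. Let $E$ be the field generated by its coefficients. Suppose that the centre is one of several critical points, and that $\Pi$ is ordinary at every prime of $E$ above a good odd prime $p$. We show that for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor, the algebraic part of the single number $|L(\half,\Pi\otimes\chi)|^2$ generates $E(\chi)$ over $\Q(\mu_p)$. In the ordinary case, this extends results of Luo--Ramakrishnan, Sun and Blomer--Burungale--Michel--Min from modular forms to $L$-functions of arbitrarily large degree, including every odd symmetric power of Ramanujan's $\Delta$.

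The proof needs no estimate for moments of central values. We use $p$-adic interpolation to move a coincidence between central values into the region of absolute convergence, where it becomes an identity of Euler products.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Theorems of Shimura, and the conjectures of Deligne that generalise them, say that a critical value of an $L$-function, divided by a period, lies in the field generated by the coefficients of that $L$-function. One may ask whether it lies in any smaller field. At the centre of the functional equation this question refines the problem of non-vanishing, since a value that generates a large field is certainly not zero.

For a classical newform $f$ with Hecke field $\Q_f$, much is known. Luo and Ramakrishnan \cite{LR97} showed that twisted central values, taken together, determine $f$ and generate its Hecke field. Sun \cite{Sun19} proved that for almost all $\chi$ in a cyclotomic tower, one value suffices to generate the cyclotomic Hecke field $\Q_f(\chi)$. Under mild hypotheses on $f$, Blomer, Burungale, Michel and Min \cite{BBMM} proved that the square of its absolute value already generates $\Q_f(\chi)$ over $\Q(\mu_p)$. This last form of the statement is the most demanding, because the absolute value forgets the roots of unity contributed by the Gauss sum and the root number.

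These proofs, like Rohrlich's proof of non-vanishing \cite{Roh84}, evaluate twisted moments of central values over a Galois orbit of characters. If the $L$-function has degree $D$ over $\Q$, then $|L|^2$ has conductor about $p^{2Dn}$ on an orbit of about $p^n$ characters. The case $D=2$ is already difficult, and for $D\geq 4$ no asymptotic formula for such a second moment is known.

In this paper we prove generation by a single central value for two families of $L$-functions of unbounded degree, at ordinary primes. We note some features of the result.
\begin{itemize}
\item[--] There is no restriction on the rank. In the Rankin--Selberg case the base field is arbitrary and there is no self-duality assumption. Hilbert and Bianchi modular forms are the simplest examples.
\item[--] The characters may have any tame part, and the finite set of exceptions does not depend on the choice of period.
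\item[--] Ordinarity at one prime of the Hecke field gives generation over the Hecke field. It also gives generation over $\Q(\mu_p)$ up to an explicitly bounded index.
\end{itemize}

\subsection{Our results}\label{sec:results}
We abbreviate `regular algebraic cuspidal automorphic representation' to RACAR. Throughout, $\Pi$ is of one of the following two types.
\begin{itemize}
\item[(S)] $F$ is totally real, $\Pi$ is a unitary RACAR of $\GL_{2m}(\A_F)$ with a Shalika model, and $L(s,\Pi)$ is its standard $L$-function.
\item[(R)] $F$ is any number field, $\Pi=\pi\times\pi'$ is a pair of unitary RACARs of $\GL_{m+1}(\A_F)$ and $\GL_m(\A_F)$ of balanced weight (see \S\ref{sec:reps}), and $L(s,\Pi)$ is their Rankin--Selberg $L$-function.
\end{itemize}
Here $m\geq1$, and our $L$-functions have no archimedean factors. In both cases the centre $s=\half$ is critical. We will usually assume that it is not the only critical point, that is:
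\begin{equation}\tag{Crit}\label{eq:crit}
\text{the point $s=\tfrac32$ is critical for $L(s,\Pi)$.}
\end{equation}
For a modular form of even weight $k$, and for each of its odd symmetric powers, this says $k\geq4$.

Fix an odd prime $p$. \emph{We always assume that $p$ is unramified in $F$, and that $\Pi$ is unramified above $p$.} Write $L^{(p)}$ for the $L$-function with its factors above $p$ removed, and expand
\[
L^{(p)}(s+\half,\Pi)=\sum_{p\nmid n}c_\Pi(n)n^{-s}.
\]
The \emph{Hecke field} of $L(s,\Pi)$ is the number field $E$ generated by the $c_\Pi(n)$. For a standard $L$-function over $\Q$ it is the field of rationality of $\Pi$, by strong multiplicity one.

Let $\chi$ run over the non-trivial Dirichlet characters of $p$-power conductor, regarded as Hecke characters of $F$ through the norm. We call $\Omega^\pm\in\C^\times$ \emph{periods} if the numbers
\[
\cL(\chi):=|L(\half,\Pi\otimes\chi)|^2\big/\Omega^{\chi(-1)}
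\]
satisfy $\sigma(\cL(\chi))=\cL(\chi^\sigma)$ for all $\sigma\in\Aut(\C/E)$. Periods exist by known rationality theorems (see \S\ref{sec:rationality}), and then $\cL(\chi)\in E(\chi)$. In this setting, the question of \cite{LR97,Sun19,BBMM} takes the following form.

\begin{problem}
Is $\Q(\mu_p,\cL(\chi))=E(\chi)$ for all but finitely many $\chi$ of $p$-power conductor?
\end{problem}

Let $\delta\in[0,1]$ be the proportion of the embeddings $E\hookrightarrow\overline{\Q}_p$ at which $\Pi$ is ordinary (Definition \ref{def:ordinary}). For a newform, this is the proportion of embeddings that send $a_p$ to a unit. Our main result is:

\begin{theoremintro}\label{thm:A}
Suppose that \eqref{eq:crit} holds and that $\delta>0$. Then for all but finitely many $\chi$ of $p$-power conductor, and for every choice of periods,
\begin{enumerate}
\item[(i)] $E(\mu_p,\cL(\chi))=E(\chi)$;
\item[(ii)] $[E(\chi):\Q(\mu_p,\cL(\chi))]\leq 1/\delta$.
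\end{enumerate}
In particular the Generation Problem has a positive answer if $\delta>\half$, and so whenever $\Pi$ is ordinary at every prime of $E$ above $p$.
\end{theoremintro}

For example, the theorem applies to all odd symmetric powers of $\Delta$ at every odd prime $p\nmid\tau(p)$; see \S\ref{sec:sym}. We deduce it from a rigidity statement, which says that a multiplicative relation between central values must come from a relation between Euler products.

\begin{theoremintro}\label{thm:B}
Let $\Pi_1,\dots,\Pi_e$ be of type \textup{(S)} or \textup{(R)}, possibly over different fields. Suppose that they satisfy \eqref{eq:crit} and are ordinary for a fixed isomorphism $\C\cong\overline{\Q}_p$. Let $\eta_i$ be characters of $p$-power conductor, let $k_i\in\Z$, and let $u\geq2$ be an integer prime to $p$. For $\chi$ of sufficiently large $p$-power order, put
\[
P(\chi)=\prod_{i=1}^e|L(\half,\Pi_i\otimes\eta_i\chi)|^{k_i}.
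\]
If $P(\chi^u)=P(\chi)$ for infinitely many such $\chi$, then $\prod_iL^{(p)}(s,\Pi_i\otimes\eta_i)^{k_i}=1$ identically in $s$.
\end{theoremintro}

Condition \eqref{eq:crit} excludes elliptic curves. For these we prove a weaker statement, starting from one non-zero value.

\begin{theoremintro}\label{thm:C}
Let $A/F$ be an elliptic curve with good ordinary reduction at all primes above $p$. Suppose either that $m=1$ and $A$ corresponds to a cuspidal representation of $\GL_2(\A_F)$ of weight zero, or that $m\geq 1$, $F=\Q$ and $A$ does not have complex multiplication. Let $\Pi=\Sym^{2m-1}A$, and let $\psi\neq1$ be a character modulo $p$ with $L(\half,\Pi\otimes\psi)\neq0$. Then for all but finitely many $\chi$ of $p$-power order, the number
\[
\big|L(\half,\Pi\otimes\psi\chi)\big/L(\half,\Pi\otimes\psi)\big|^2
\]
generates $\Q(\psi\chi)$ over $\Q(\psi,\mu_p)$.
\end{theoremintro}

\subsection{Leaving the centre}
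Although it is defined by a complex absolute value, $|L(\half,\Pi\otimes\chi)|^2$ is the product of a central value of $\Pi$ and a central value of its contragredient. Up to factors depending only on the order and sign of $\chi$, it is therefore interpolated by a bounded power series, a product of two $p$-adic $L$-functions. The hypothesis of Theorem \ref{thm:B} forces a quotient of such series to be invariant under $t\mapsto t^u$, and hence to be constant.

The same series also interpolate the values at $s=\tfrac32$. Thus the relation we started with holds at $s=\tfrac32$ too, now for \emph{all} characters of large order. There the Euler products converge absolutely, and orthogonality of characters recovers their coefficients.

An automorphism of $\C$ that fixes $\cL(\chi)$ gives a coincidence between central values of two Galois conjugates of $\Pi$. Theorem \ref{thm:B} does not apply to it at once, because the automorphism also raises $\chi$ to a power that varies with $\chi$. We use Theorem \ref{thm:B} twice. The first application shows that $\chi$ can only move by a character of bounded conductor. The second shows that neither $\chi$ nor the $L$-function can move at all, provided both conjugates are ordinary. Counting embeddings then gives Theorem \ref{thm:A}.

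\subsection{Relation to previous literature}
The closest results are those of \cite{LR97,Sun19,BBMM}. They concern classical modular forms, and need neither ordinarity nor \eqref{eq:crit}. Kwon \cite{Kwo} treats $\GL_2$ over number fields for certain $\Zp$-twists, and Kwon--Sun \cite{KS24} treat Hecke $L$-values of totally real fields. The related problem of determining a representation from its $p$-power twists is studied in \cite{LR97} and, for $\GL_3$, by Nastasescu \cite{Nas}. We know of no earlier generation result for cyclotomic twists of central values in degree at least $4$.

The $p$-adic $L$-functions we use are due to Dimitrov--Januszewski--Raghuram \cite{DJR20} and Januszewski \cite{Jan24}. Those authors pass from $s=\tfrac32$ to $s=\half$ to prove that almost all twisted central values are non-zero, an idea that goes back to Greenberg \cite{Gre85}. Theorem \ref{thm:A} strengthens their non-vanishing theorems for cyclotomic twists, under our standing assumptions on $p$. The device of showing that a quotient of $p$-adic $L$-functions is constant, and then evaluating it at another critical point, is used by Loeffler--Williams \cite[\S9.5]{LW} to compute archimedean zeta integrals; they credit it to Skinner.

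\subsection{Possible generalisations}
We do not solve the Generation Problem in full. If $0<\delta\leq\half$ we obtain only the bound in Theorem \ref{thm:A}(ii), since we cannot compare an ordinary conjugate of $\Pi$ with a non-ordinary one. If $\delta=0$ we obtain nothing. On the other hand, the proof of Theorem \ref{thm:A} uses only the properties of $L(s,\Pi)$ recalled in \S\ref{sec:prelim}. It should therefore apply to other $L$-functions once the corresponding rationality theorem and bounded $p$-adic $L$-function are available.

\section{Preliminaries: automorphic $L$-functions}\label{sec:prelim}

\subsection{Characters}
We fix an isomorphism $\C\cong\overline{\Q}_p$ and use it to identify the two fields. The symbol $|\cdot|$ always denotes the \emph{complex} absolute value.

For $x\in\Zp^\times$ write $x=\omega(x)(1+p)^{\ell(x)}$, where $\omega$ is the Teichm\"uller character and $\ell(x)\in\Zp$. For $\zeta\in\mu_{p^\infty}$ let $\chi_\zeta(x)=\zeta^{\ell(x)}$. This character is even, and has conductor $p^{n+1}$ if $\zeta$ has order $p^n>1$. Every Dirichlet character of $p$-power conductor is uniquely of the form $\psi\chi_\zeta$ with $\psi^{p-1}=1$.

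Let $\chi$ have conductor $p^\beta$. As $p$ is unramified in $F$, the character $\chi\circ N_{F/\Q}$ has conductor exponent $\beta$ at each prime above $p$. Its Gauss sum $G(\chi)$ satisfies
\begin{equation}\label{eq:gauss}
G(\chi)G(\overline\chi)=\big(\chi(-1)p^\beta\big)^{[F:\Q]}.
\end{equation}
The papers we quote normalise Gauss sums in different ways. This will not matter, as only the product \eqref{eq:gauss} enters our arguments.

\subsection{Galois conjugates}\label{sec:reps}
In case (R), we say the weight is \emph{balanced} if the algebraic representation of $\Res_{F/\Q}(\GL_{m+1}\times\GL_m)$ for which $\Pi$ is cohomological has a non-zero vector fixed by the diagonal $\Res_{F/\Q}\GL_m$. Put $d=m$ in case (S), and $d=m(m+1)/2$ in case (R).

For $\sigma\in\Aut(\C)$ there is a conjugate representation $\Pi^\sigma$, and there are only finitely many of these \cite[Thm.~3.13]{Clo90}. The weight of $\Pi^\sigma$ is obtained from that of $\Pi$ by permuting the embeddings of $F$, and the existence of a Shalika model is preserved \cite[Thm.~3.6.2]{GR14}. Thus $\Pi^\sigma$ is again unitary, of the same type, and unramified above $p$, and it satisfies \eqref{eq:crit} if $\Pi$ does. By unitarity the complex conjugate $\overline\Pi$ is the contragredient of $\Pi$, so $(\overline\Pi)^\sigma=\overline{\Pi^\sigma}$.

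\subsection{The $L$-function of $\Pi$}\label{sec:L}
After the shift by $\half$, the local $L$-factors are equivariant under $\Aut(\C)$ (see \cite[Lem.~4.6]{Clo90} and \cite[Prop.~3.17]{Rag10}). Hence $c_{\Pi^\sigma}(n)=\sigma(c_\Pi(n))$. If $\chi\neq1$ has $p$-power conductor, then the local factors of $\Pi^\sigma\otimes\chi$ above $p$ are trivial, and so
\begin{equation}\label{eq:twist}
L(s+\half,\Pi^\sigma\otimes\chi)=\sum_{p\nmid n}\sigma(c_\Pi(n))\chi(n)n^{-s}.
\end{equation}
In particular this function depends only on $\chi$ and on $\sigma|_E$. It is entire and has the usual functional equation. The Dirichlet series for $\log L(s,\Pi)$ converges absolutely for $\Re(s)>1$, by \cite[Thm.~5.3]{JS81}.

\begin{lemma}\label{lem:inner}
Let $\sigma,\tau\in\Aut(\C)$, and let $\eta,\eta'$ have $p$-power conductor. If
\[
L^{(p)}(s,\Pi^\sigma\otimes\eta)=L^{(p)}(s,\Pi^\tau\otimes\eta'),
\]
then $\eta=\eta'$ and $\sigma|_E=\tau|_E$.
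\end{lemma}

\begin{proof}
It suffices to prove that $\theta=\eta'\eta^{-1}$ is trivial. Suppose not. Comparing coefficients and using \eqref{eq:twist}, we have
\[
L(s,\Pi^\sigma)=L(s,\Pi^\tau\otimes\theta)\prod_{i=1}^{D}(1-a_ip^{-s})^{-1},
\]
where the product is the Euler factor of $\Pi^\sigma$ above $p$, so that $D=2d[F:\Q]$ and $a_i\neq0$. There is a similar identity for the contragredients, with $a_i^{-1}$ in place of $a_i$. Dividing the two functional equations, we find that
\[
\prod_i\frac{1-a_i^{-1}p^{s-1}}{1-a_ip^{-s}}
\]
is an exponential function times a quotient of $\Gamma$-factors. It therefore has no zeros or poles with large imaginary part. Being periodic, it has none at all. So the multisets $\{a_i\}$ and $\{pa_i\}$ are equal, which is impossible.
\end{proof}

\subsection{Rationality of $L$-values}\label{sec:rationality}
We use the following weak form of the known rationality theorems, in which the periods are absorbed into a constant.

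\begin{theorem}[Grobner--Raghuram, Raghuram]\label{thm:rational}
For each $\sigma\in\Aut(\C)$ there are $C^\pm(\Pi,\sigma)\in\C^\times$ such that, for all Dirichlet characters $\chi$,
\[
\sigma\left(\frac{L(\half,\Pi\otimes\chi)}{G(\chi)^d}\right)=C^{\chi(-1)}(\Pi,\sigma)\cdot\frac{L(\half,\Pi^\sigma\otimes\chi^\sigma)}{G(\chi^\sigma)^d}.
\]
\end{theorem}

In case (S) this follows from \cite[Thm.~7.1.2]{GR14}. In case (R) it follows from \cite[Thm.~1.1 and \S1.2]{Rag16}, the behaviour of the periods under twisting being given by \cite{RS08}.

\begin{corollary}\label{cor:rational}
For each $\sigma\in\Aut(\C)$ there are $D^\pm(\sigma)\in\C^\times$ such that, for all $\chi\neq 1$ of $p$-power conductor,
\[
\sigma\big(|L(\half,\Pi\otimes\chi)|^2\big)=D^{\chi(-1)}(\sigma)\cdot|L(\half,\Pi^\sigma\otimes\chi^\sigma)|^2.
\]
Moreover, periods $\Omega^\pm$ in the sense of \S\ref{sec:results} exist.
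\end{corollary}

\begin{proof}
We have $|L(\half,\Pi\otimes\chi)|^2=L(\half,\Pi\otimes\chi)L(\half,\overline\Pi\otimes\overline\chi)$. Multiply the identities of Theorem \ref{thm:rational} for $(\Pi,\chi)$ and $(\overline\Pi,\overline\chi)$. The Gauss sums cancel, because \eqref{eq:gauss} is rational and is the same for $\chi$ and $\chi^\sigma$. This proves the first claim.

If all the values of a given sign vanish, any number is a period for that sign. Otherwise, choose $\chi_0$ of that sign with $L(\half,\Pi\otimes\chi_0)\neq0$. Let $\Omega^\pm>0$ be the sum of $|L(\half,\Pi\otimes\chi)|^2$ over all $\chi$ with the same sign and conductor as $\chi_0$. If $\sigma$ fixes $E$, then $\sigma(\Omega^\pm)=D^\pm(\sigma)\Omega^\pm$ by the first claim and \eqref{eq:twist}. Hence $\sigma(\cL(\chi))=\cL(\chi^\sigma)$.
\end{proof}

\subsection{Ordinarity and $p$-adic $L$-functions}

\begin{definition}\label{def:ordinary}
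In case (S), we say $\Pi$ is \emph{ordinary} if at each prime above $p$ it is ordinary for the parabolic of type $(m,m)$, in the sense of \cite{DJR20}. In case (R), we say $\Pi$ is \emph{ordinary} if $\pi$ and $\pi'$ are nearly ordinary for the Borel at each prime above $p$, in the sense of \cite{Jan24}. Both conditions refer to our fixed isomorphism $\C\cong\overline{\Q}_p$.

An embedding $E\hookrightarrow\C$ is \emph{ordinary} if it is the restriction of some $\sigma\in\Aut(\C)$ with $\Pi^\sigma$ ordinary. We define $\delta$ so that there are $\delta[E:\Q]$ ordinary embeddings.
\end{definition}

Ordinarity is preserved on passing to the contragredient, so $\overline\Pi$ is ordinary if $\Pi$ is.

\begin{theorem}[Dimitrov--Januszewski--Raghuram, Januszewski]\label{thm:measure}
Let $\Pi$ be ordinary. There is a bounded measure $\mu_\Pi$ on $\Zp^\times$, with values in a finite extension of $\Qp$, with the following property. For each $j\in\Z$ such that $\half+j$ is critical, there are $C_j^\pm,\gamma_j\in\C^\times$ such that
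\begin{equation}\label{eq:interpolation}
\int_{\Zp^\times}\chi(x)x^{-j}\,d\mu_\Pi(x)=C_j^{\chi(-1)}\,\gamma_j^{\,\beta}\,G(\overline\chi)^d\,L(\half+j,\Pi\otimes\chi)
\end{equation}
for every $\chi$ of conductor $p^\beta$ with $\beta\geq1$.
\end{theorem}

This is \cite[Thm.~B]{DJR20} in case (S) and \cite[Thm.~A]{Jan24} in case (R). The measures constructed there live on the ray class group of $F$ of level $p^\infty$, and we push them forward to $\Zp^\times$ along the inverse of the cyclotomic character. Both theorems apply to all characters ramified at every prime above $p$, as $\Pi$ is unramified there. Apart from the Gauss sum, the factor at $v\mid p$ in their interpolation formulae is a fixed number raised to the conductor exponent at $v$. In our situation each of these exponents is $\beta$.

The essential point for us is that the \emph{same} measure serves for all critical $j$.

\section{Interpolating absolute values}

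\subsection{A power series}
Let $\Lambda$ be the ring of power series in $t-1$ whose coefficients are bounded and lie in some finite extension of $\Qp$. It is a domain, and is stable under $t\mapsto t^u$ for $u\in\Zp^\times$, and under $t\mapsto\varepsilon t$ for $\varepsilon\in\mu_{p^\infty}$. By Weierstrass preparation, a non-zero element of $\Lambda$ has finitely many zeros in the open unit disc about $1$.

\begin{definition}
For $\Pi$ ordinary and $\eta$ of $p$-power conductor, let
\[
\Phi_{\Pi,\eta}(t)=\int_{\Zp^\times}\eta(x)t^{\ell(x)}\,d\mu_\Pi(x)\cdot\int_{\Zp^\times}\overline\eta(x)t^{-\ell(x)}\,d\mu_{\overline\Pi}(x)\ \in\Lambda.
\]
\end{definition}

\begin{proposition}\label{prop:Phi}
Let $\Pi$ be ordinary and satisfy \eqref{eq:crit}. For each sufficiently large $n$, there are $A_n\in\C^\times$ and $B_n>0$ such that, for all $\zeta$ of order $p^n$,
\begin{align}
\Phi_{\Pi,\eta}(\zeta)&=A_n\cdot|L(\half,\Pi\otimes\eta\chi_\zeta)|^2,\label{eq:centre}\\
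\Big|\Phi_{\Pi,\eta}\Big(\frac{\zeta}{1+p}\Big)\Big|&=B_n\cdot|L(\tfrac32,\Pi\otimes\eta\omega\chi_\zeta)|^2.\label{eq:right}
\end{align}
\end{proposition}

\begin{proof}
For large $n$, the characters $\eta\chi_\zeta$ and $\theta=\eta\omega\chi_\zeta$ have conductor $p^{n+1}$, and their signs do not depend on $\zeta$. Then \eqref{eq:centre} follows from \eqref{eq:interpolation} with $j=0$, applied to $\Pi$ and $\overline\Pi$, together with \eqref{eq:gauss}.

At $t=\zeta/(1+p)$ the two integrands are $\theta(x)x^{-1}$ and $\overline\theta(x)x$. By \eqref{eq:crit}, the point $\tfrac32$ is critical for $\Pi$, and $-\half$ is critical for $\overline\Pi$. Using \eqref{eq:interpolation} and \eqref{eq:gauss} again, we see that $\Phi_{\Pi,\eta}(t)$ equals
\[
L(\tfrac32,\Pi\otimes\theta)\,L(-\half,\overline\Pi\otimes\overline\theta)
\]
times a non-zero constant depending only on $n$. The functional equation relates the second factor to the first. The $\Gamma$-factors in it are finite and non-zero, by criticality, and depend only on the sign of $\theta$. The absolute value of the $\varepsilon$-factor depends only on the conductor of $\theta$. This gives \eqref{eq:right}.
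\end{proof}

We record the non-vanishing theorem of \cite{DJR20,Jan24} in the form that we need.

\begin{corollary}\label{cor:nonzero}
Assume \eqref{eq:crit}. If $\Pi$ is ordinary, then $\Phi_{\Pi,\eta}\neq0$. If $\delta>0$, then for all but finitely many $\chi$ of $p$-power conductor, we have $L(\half,\Pi^\sigma\otimes\chi)\neq0$ for every $\sigma$.
\end{corollary}

\begin{proof}
The right-hand side of \eqref{eq:right} is non-zero, which gives the first claim. For an ordinary conjugate of $\Pi$, the second claim follows from \eqref{eq:centre}, letting $\eta$ run over the characters modulo $p$. It extends to all conjugates by Corollary \ref{cor:rational}.
\end{proof}

\subsection{Two rigidity lemmas}
The first lemma is $p$-adic and the second is archimedean.

\begin{lemma}\label{lem:constant}
Let $H\in\operatorname{Frac}(\Lambda)$, and let $u\geq2$ be an integer prime to $p$. If $H(\zeta^u)=H(\zeta)$ for infinitely many $\zeta\in\mu_{p^\infty}$, then $H$ is constant.
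\end{lemma}

\begin{proof}
Clearing denominators and applying Weierstrass preparation, we get $H(t^u)=H(t)$. Expand $H$ as a Laurent series in $t-1$ and subtract its constant term. If the result is non-zero, its leading term is $c(t-1)^k$ with $c\neq0$ and $k\neq0$. Since $t^u-1=u(t-1)+\cdots$, invariance gives $u^k=1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:fourier}
Let $b(a)$ be complex numbers, indexed by the integers $a>1$ prime to $p$, with $\sum|b(a)|<\infty$. Suppose that for all large $n$, the function
\[
S(\zeta)=\Re\sum_a b(a)\chi_\zeta(a)
\]
is constant on the roots of unity of order $p^n$. Then $b(a)=0$ for all $a$.
\end{lemma}

\begin{proof}
For a positive rational $p$-adic unit $x$, let $e_n(x)$ be the mean of $\chi_\zeta(x)$ over the $\zeta$ of order $p^n$. Then $|e_n(x)|\leq1$ and $e_n(1)=1$. If $x\neq1$, then $x$ is not a root of unity, so $\ell(x)\neq0$; and $e_n(x)=0$ as soon as $p^{n-1}\nmid\ell(x)$.

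Fix $a_0>1$ prime to $p$, and take the mean of $2S(\zeta)\chi_\zeta(a_0)^{-1}$. For large $n$ it vanishes, since $S$ is constant and $e_n(1/a_0)=0$. Thus
\[
\sum_a\Big(b(a)\,e_n(a/a_0)+\overline{b(a)}\,e_n\big(1/(aa_0)\big)\Big)=0.
\]
By dominated convergence, the left-hand side tends to $b(a_0)$ as $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
By Corollary \ref{cor:nonzero}, $P(\chi_\zeta)$ is defined and non-zero for $\zeta$ of large order, and we may form
\[
H=\prod_i\Phi_{\Pi_i,\eta_i}^{\,k_i}\in\operatorname{Frac}(\Lambda)^\times.
\]
By \eqref{eq:centre}, the quotient $H(\zeta)/P(\chi_\zeta)^2$ depends only on the order of $\zeta$, once this is large. As $\zeta$ and $\zeta^u$ have the same order, the hypothesis gives $H(\zeta^u)=H(\zeta)$ for infinitely many $\zeta$. By Lemma \ref{lem:constant}, $H$ is a non-zero constant.

Now evaluate $H$ at $\zeta/(1+p)$ and take complex absolute values. By \eqref{eq:right}, for all large $n$ the product
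\[
\prod_i|L(\tfrac32,\Pi_i\otimes\eta_i\omega\chi_\zeta)|^{k_i}
\]
is constant on the $\zeta$ of order $p^n$. Write
\[
\sum_ik_i\log L^{(p)}(s,\Pi_i\otimes\eta_i)=\sum_{a>1,\ p\nmid a}\lambda(a)a^{-s},
\]
which converges absolutely at $s=\tfrac32$. The logarithm of the product above is $\Re\sum_ab(a)\chi_\zeta(a)$, where $b(a)=\lambda(a)\omega(a)a^{-3/2}$. Lemma \ref{lem:fourier} gives $\lambda(a)=0$ for all $a$, as required. \qed

\section{Generating the Hecke field}

In this section we assume \eqref{eq:crit} and $\delta>0$. All characters have $p$-power conductor, and we discard the finitely many that are excluded by Corollary \ref{cor:nonzero} or have conductor dividing $p$.

\subsection{Removing the period}

\begin{notation}\label{not:u}
Let $M\subset\C$ be the Galois closure of $E(\mu_{p-1})$ over $\Q$. Let $p^{r-1}$ be the exact power of $p$ dividing $[M:\Q]$, and put
\[
u=1+(p-1)p^r.
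\]
Note that $\eta^u=\eta$ if the conductor of $\eta$ divides $p^{r+1}$. For $\sigma\in\Aut(\C)$, define
\[
R_\sigma(\chi)=\left|\frac{L(\half,\Pi^\sigma\otimes\chi^u)}{L(\half,\Pi^\sigma\otimes\chi)}\right|^2.
\]
We write $R(\chi)$ for $R_{\mathrm{id}}(\chi)$, and put $K_\chi=\Q(\mu_p,R(\chi))$.
\end{notation}

By \eqref{eq:twist}, $R_\sigma$ depends only on $\sigma|_E$. Since $\chi$ and $\chi^u$ have the same sign, Corollary \ref{cor:rational} gives
\begin{equation}\label{eq:R}
\sigma(R(\chi))=R_\sigma(\chi^\sigma).
\end{equation}

\begin{lemma}\label{lem:period}
For every choice of periods, $K_\chi\subset\Q(\mu_p,\cL(\chi))\subset E(\chi)$.
\end{lemma}

\begin{proof}
The degree of $M\cap\Q(\mu_{p^\infty})$ is not divisible by $p^r$, so this field lies in $\Q(\mu_{p^r})$. As $u\equiv1\bmod p^r$, there is an element $g\in\Gal(M(\mu_{p^\infty})/M)$ that raises each $p$-power root of unity to the power $u$. Then $\chi^g=\chi^u$, and so $R(\chi)=g(\cL(\chi))/\cL(\chi)$.

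The group $\Gal(M(\mu_{p^\infty})/\Q)$ embeds in $\Gal(M/\Q)\times\Zp^\times$, and $g$ maps to $(1,u)$. Thus $g$ is central, and it preserves every subfield of $M(\mu_{p^\infty})$. Hence $R(\chi)\in\Q(\cL(\chi))$. The second inclusion holds because the order of $\chi$ is divisible by $p$.
\end{proof}

It is therefore enough to prove Theorem \ref{thm:A} with $K_\chi$ in place of $\Q(\mu_p,\cL(\chi))$.

\subsection{Separating nearby conjugates}

\begin{lemma}\label{lem:separate}
The following holds for all but finitely many $\zeta\in\mu_{p^\infty}$. Let $\sigma,\tau$ be ordinary embeddings of $E$, and let $\eta,\eta'$ have conductor dividing $p^{r+1}$. If
\[
R_\sigma(\eta\chi_\zeta)=R_\tau(\eta'\chi_\zeta),
\]
then $\sigma=\tau$ and $\eta=\eta'$.
\end{lemma}

\begin{proof}
There are finitely many quadruples $(\sigma,\tau,\eta,\eta')$. So it suffices to fix one for which the equality holds for infinitely many $\zeta$, and to prove that $\sigma=\tau$ and $\eta=\eta'$. Extend $\sigma$ and $\tau$ to $\C$ in such a way that $\Pi^\sigma$ and $\Pi^\tau$ are ordinary, and put
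\[
P(\chi)=|L(\half,\Pi^\sigma\otimes\eta\chi)|^2\cdot|L(\half,\Pi^\tau\otimes\eta'\chi)|^{-2}.
\]
Since $\eta^u=\eta$ and $(\eta')^u=\eta'$, the equality says that $P(\chi_\zeta^u)=P(\chi_\zeta)$. By Theorem \ref{thm:B} we have $L^{(p)}(s,\Pi^\sigma\otimes\eta)=L^{(p)}(s,\Pi^\tau\otimes\eta')$, and we conclude by Lemma \ref{lem:inner}.
\end{proof}

\begin{lemma}\label{lem:wild}
For all but finitely many $\chi$, we have $MK_\chi=M(\chi)$.
\end{lemma}

\begin{proof}
Write $\chi=\psi\chi_\zeta$, with $\psi^{p-1}=1$ and $\zeta$ of order $p^n$, so that $M(\chi)=M(\zeta)$. As $\mu_p\subset K_\chi$, the group $\Gal(M(\zeta)/MK_\chi)$ is a subgroup of the cyclic $p$-group $(1+p\Z)/(1+p^n\Z)$. If it is non-trivial, it contains $1+p^{n-1}$. This element fixes $E$ and $\psi$, and sends $\zeta$ to $\varepsilon\zeta$ with $\varepsilon$ of order $p$. By \eqref{eq:R}, we get $R(\psi\chi_\varepsilon\chi_\zeta)=R(\psi\chi_\zeta)$.

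Choose $\sigma$ with $\Pi^\sigma$ ordinary, and apply it to this equality. We obtain
\[
R_\sigma\big(\psi^\sigma\chi_{\sigma(\varepsilon)}\cdot\chi_{\sigma(\zeta)}\big)=R_\sigma\big(\psi^\sigma\cdot\chi_{\sigma(\zeta)}\big).
\]
The characters $\psi^\sigma\chi_{\sigma(\varepsilon)}$ and $\psi^\sigma$ are distinct, and their conductors divide $p^2$. For large $n$, this contradicts Lemma \ref{lem:separate}.
\end{proof}

\subsection{Separating all ordinary conjugates}
We call an embedding $E(\chi)\hookrightarrow\C$ \emph{ordinary} if its restriction to $E$ is ordinary.

\begin{proposition}\label{prop:injective}
For all but finitely many $\chi$, two ordinary embeddings of $E(\chi)$ that agree on $K_\chi$ are equal.
\end{proposition}

\begin{proof}
Write $\chi=\psi\chi_\zeta$ as above, with $n$ large. Extend the two embeddings to $\sigma,\tau\in\Aut(\C)$, and let $h=\sigma^{-1}\tau$. Then $h$ fixes $K_\chi$, so $h(\zeta)=\zeta^a$ for some $a\equiv1\bmod p$.

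Since $M/\Q$ is Galois, $h^{[M:\Q]}$ fixes $M$ as well as $K_\chi$. By Lemma \ref{lem:wild} it fixes $\zeta$, so $a^{[M:\Q]}\equiv1\bmod p^n$. As $p$ is odd and $a\equiv1\bmod p$, this forces $a\equiv1\bmod p^{n-r+1}$. Hence $\tau(\zeta)=\varepsilon\sigma(\zeta)$ for some $\varepsilon$ with $\varepsilon^{p^{r-1}}=1$. We may therefore write
\[
\chi^\sigma=\eta\chi_{\sigma(\zeta)},\qquad\chi^\tau=\eta'\chi_{\sigma(\zeta)},
\]
where $\eta=\psi^\sigma$ and $\eta'=\psi^\tau\chi_\varepsilon$ have conductor dividing $p^r$.

By \eqref{eq:R}, the equality $\sigma(R(\chi))=\tau(R(\chi))$ reads $R_\sigma(\eta\chi_{\sigma(\zeta)})=R_\tau(\eta'\chi_{\sigma(\zeta)})$. Since $\sigma(\zeta)$ has order $p^n$, Lemma \ref{lem:separate} applies for large $n$. It gives $\sigma|_E=\tau|_E$ and $\chi^\sigma=\chi^\tau$, so $\sigma$ and $\tau$ agree on $E(\chi)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
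Let $\chi$ be as in Proposition \ref{prop:injective}. Fix an ordinary embedding of $E(\chi)$. Any embedding that agrees with it on $EK_\chi$ is also ordinary, and so is equal to it. Hence $EK_\chi=E(\chi)$.

The field $E(\chi)$ has $\delta[E(\chi):\Q]$ ordinary embeddings, and their restrictions to $K_\chi$ are distinct. Hence $[K_\chi:\Q]\geq\delta[E(\chi):\Q]$, that is, $[E(\chi):K_\chi]\leq1/\delta$.

Parts (i) and (ii) now follow from Lemma \ref{lem:period}. If $\delta>\half$, then the index in (ii) is an integer less than $2$. \qed

\begin{remark}
Take the periods constructed in Corollary \ref{cor:rational}, so that $\cL(\chi)$ is totally real. If $\delta>\half$, Theorem \ref{thm:A} shows that $\Q(\cL(\chi))$ has index dividing $(p-1)/2$ in the maximal real subfield of the CM field $E(\chi)$. For $p=3$, it is the whole real subfield.

For any $\delta>0$, part (i) has a consequence that mentions no periods. In an $\Aut(\C/E)$-orbit of characters of large conductor, at most $p-1$ characters share the same value of $|L(\half,\Pi\otimes\chi)|$.
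\end{remark}

\section{Symmetric powers and elliptic curves}

\subsection{Symmetric powers}\label{sec:sym}
Let $f$ be a newform without complex multiplication, of even weight $k\geq2$, trivial character and level prime to $p$. By Newton--Thorne \cite{NT21}, all its symmetric powers are cuspidal automorphic. The representation $\Pi=\Sym^{2m-1}f$ is a unitary RACAR of $\GL_{2m}(\A_\Q)$, of weight
\[
\tfrac{k-2}{2}\cdot(2m-1,\,2m-3,\,\dots,\,1-2m).
\]
Its partial exterior square $L$-function is $\prod_{i=0}^{m-1}L^S(s,\Sym^{4i}f)$. The factor with $i=0$ has a pole at $s=1$, and the others are non-zero there \cite{JS76}. So $\Pi$ has a Shalika model \cite{JS90}, and is of type (S). It satisfies \eqref{eq:crit} if $k\geq4$, and it is ordinary whenever $f$ is. Theorem \ref{thm:A} thus gives:

\begin{corollary}
Suppose that $k\geq4$ and that $a_p(f)$ is coprime to $p$. Then the Generation Problem has a positive answer for every odd symmetric power of $f$.
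\end{corollary}

\begin{example}
Take $f=\Delta$ and $p=11$, noting that $\tau(11)\equiv1\bmod 11$. Here $E=\Q$ and $u=111$. The proof of Theorem \ref{thm:A} shows that for each odd $w$, and all but finitely many $\chi$ of $11$-power conductor, the number
\[
\left|\frac{L(\half,\Sym^w\Delta\otimes\chi^{111})}{L(\half,\Sym^w\Delta\otimes\chi)}\right|^2
\]
is algebraic and generates $\Q(\chi)$ over $\Q(\mu_{11})$.
\end{example}

\subsection{Proof of Theorem \ref{thm:C}}
Here there is no second critical point, so we compare two conductors instead.

In the first case of the theorem, $\Pi$ is of type (R) with $\pi'$ trivial. In the second, it is of type (S) by \S\ref{sec:sym}. In both cases $E=\Q$, $\overline\Pi=\Pi$, and $\Pi$ is ordinary. Let $\alpha$ be the product, over the primes $v\mid p$ of $F$, of the unit roots of the Frobenius polynomials of $A$. Then $\alpha\overline\alpha=p^{[F:\Q]}$. As $\alpha$ is a $p$-adic unit and $\overline\alpha$ is not, no positive power of $\alpha$ is real.

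Up to a real factor, the constant $\gamma_0$ of Theorem \ref{thm:measure} is the inverse of the product of the ordinary $U_v$-eigenvalues. If $\alpha_v$ is the unit root at $v$, then up to a power of $p^{1/2}$ that eigenvalue is $\prod_{i=0}^{m-1}\alpha_v^{2m-1-i}\overline\alpha_v^{\,i}$. Hence $\gamma_0\in\R^\times\cdot\alpha^{-m^2}$.

Put $\Phi=\Phi_{\Pi,\psi}$. Since $\psi\neq1$, the character $\psi\chi_\zeta$ has conductor $p^\beta$ with $\beta\geq1$ for every $\zeta\in\mu_{p^\infty}$, including $\zeta=1$. By \eqref{eq:interpolation} and \eqref{eq:gauss},
\begin{equation}\label{eq:elliptic}
\Phi(\zeta)=C\,\gamma^\beta\,|L(\half,\Pi\otimes\psi\chi_\zeta)|^2,
\end{equation}
where $C\neq0$ is independent of $\zeta$, and $\gamma=p^{d[F:\Q]}\gamma_0^2$ is not real.

By Corollary \ref{cor:rational}, the number in the theorem for $\chi=\chi_\zeta$ lies in $\Q(\psi,\zeta)$, and depends $\Aut(\C/\Q(\psi))$-equivariantly on $\zeta$. Suppose that it fails to generate $\Q(\psi,\zeta)$ over $\Q(\psi,\mu_p)$ for infinitely many $\zeta$. For each of these, it is fixed by the subgroup of order $p$ in the Galois group, whose elements send $\zeta$ to $\varepsilon\zeta$ for $\varepsilon\in\mu_p$. Fix $\varepsilon$ of order $p$. By \eqref{eq:elliptic} we have $\Phi(\varepsilon\zeta)=\Phi(\zeta)$ for infinitely many $\zeta$, and hence $\Phi(\varepsilon t)=\Phi(t)$ identically.

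Now set $t=1$. The characters $\psi\chi_\varepsilon$ and $\psi$ have conductors $p^2$ and $p$, so \eqref{eq:elliptic} gives
\[
\gamma\cdot|L(\half,\Pi\otimes\psi\chi_\varepsilon)|^2=|L(\half,\Pi\otimes\psi)|^2\neq0.
\]
Thus $\gamma$ is real, a contradiction. \qed

\end{document}
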